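\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,hyperref,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{question}{Question}

\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{On zeros as the only obstruction to approximating partition functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Complex zeros are expected to determine where a partition function can be approximated efficiently on graphs of bounded degree. We prove this for the multivariate independence polynomial. For every degree bound $\Delta\ge3$ and every open set of activities, either there are no zeros and there is a deterministic polynomial time approximation scheme on each compact subset, or there is a zero and approximation is \#P-hard. We prove a similar dichotomy for spin systems with any number of spins and complex interaction matrices. The main step is to remove the hypothesis of a zero-free path from the interpolation method: absence of zeros near the target weights already forces decay of correlations, and this yields an explicit zero-free path to the trivial weights.
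\end{abstract}

\section{Introduction}
Let $G=(V,E)$ be a graph and let $\lambda\in\C^V$ be a vector of \emph{activities}. The \emph{multivariate independence polynomial} of $G$ is
\[
Z_G(\lambda):=\sum_{I\subseteq V\text{ independent}}\ \prod_{v\in I}\lambda_v .
\]
Taking all activities equal gives the univariate polynomial. Write $\mathcal Z_\Delta\subset\C$ for the set of univariate roots of graphs of maximum degree at most $\Delta$, and $\mathcal U_\Delta$ for the component of $\C\setminus\overline{\mathcal Z_\Delta}$ that contains $0$.

Peters and Regts \cite{PR} proved Sokal's conjecture that $\mathcal U_\Delta$ contains the interval $[0,\frac{(\Delta-1)^{\Delta-1}}{(\Delta-2)^\Delta})$. They closed with two questions aimed at classifying the complexity of approximating $Z_G$ in the whole complex plane, and they raised the multivariate case as well. The cardioid that they proposed as the threshold is correct in one direction \cite{BGGS}, but it need not be zero-free \cite{Buys,BBP}. De Boer, Buys, Guerini, Peters and Regts \cite{dB} then showed that \#P-hard parameters accumulate on every point of $\overline{\mathcal Z_\Delta}$. They conjectured that the complement of this set is connected, which would complete the picture, since efficient algorithms are available on $\mathcal U_\Delta$.

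In this paper we give the complete classification in the multivariate setting. It requires no information about the shape or the topology of the zero-free sets.

\begin{theorem}\label{thm:hc}
Let $\Delta\ge3$ and let $\Omega\subseteq\C$ be open. Consider graphs $G=(V,E)$ of maximum degree at most $\Delta$.
\begin{itemize}
\item[(i)] If $Z_G(\lambda)\ne0$ for all $G$ and all $\lambda\in\Omega^V$, then for every compact $K\subset\Omega$ there is a fully polynomial time approximation scheme (FPTAS) for $Z_G(\lambda)$ with $\lambda\in K^V$.
\item[(ii)] Otherwise there is a finite set $K\subset\Omega\cap\Q[i]$ such that it is \#P-hard to approximate $|Z_G(\lambda)|$ with $\lambda\in K^V$ within a factor $2$.
\end{itemize}
\end{theorem}

Every $\lambda\in\C$ is therefore of one of two types. Either there is an FPTAS for activities in some neighborhood of $\lambda$, or every neighborhood of $\lambda$ contains a finite \#P-hard set. Points of $\overline{\mathcal Z_\Delta}$ are of the second type. In the appendix we show that points of $\mathcal U_\Delta$ are of the first type.

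\begin{proposition}\label{prop:uni}
Let $\Delta\ge3$. Every point of $\mathcal U_\Delta$ has a neighborhood $\Omega$ that satisfies the hypothesis of Theorem~\ref{thm:hc}(i).
\end{proposition}

Our algorithm does not use a recursion on trees, and the dichotomy is not special to independent sets. Let $q\ge2$, orient the edges of $G$, and assign a matrix $A_e\in\C^{q\times q}$ to each edge. The partition function of this \emph{spin system} is
\[
Z_G(A):=\sum_{\sigma:V\to\{1,\dots,q\}}\ \prod_{e=(u,v)\in E}A_e(\sigma_u,\sigma_v).
\]
This includes the Ising and Potts models, proper colorings and weighted graph homomorphisms. All orientations are allowed throughout. The all-ones matrix $J$ has the same effect as an absent edge.

\begin{theorem}\label{thm:spin}
Let $q\ge2$ and $\Delta\ge3$, and let $\Omega\subseteq\C^{q\times q}$ be an open set containing $J$. Consider graphs $G=(V,E)$ of maximum degree at most $\Delta$.
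\begin{itemize}
\item[(i)] Suppose that $Z_G(A)\ne0$ for all connected $G$ that are not $\Delta$-regular and all $A\in\Omega^E$. Then for every compact $K\subset\Omega$ there is an FPTAS for $Z_G(A)$ with $A\in K^E$, valid for all $G$.
\item[(ii)] Otherwise there is a finite set $K\subset\Omega\cap\Q[i]^{q\times q}$ such that it is \#P-hard to approximate $|Z_G(A)|$ with $A\in K^E$ within a factor $2$.
\end{itemize}
\end{theorem}

The set $\Omega$ need not be connected. It may, for instance, consist of a tiny ball around $J$ and a tiny ball around a matrix of interest.

The hardness statements are short reductions from the theorem of Bez\'akov\'a, Galanis, Goldberg and \v{S}tefankovi\v{c} \cite{BGGS}. The main work goes into the algorithms, which hold in greater generality.

\begin{theorem}\label{thm:alg}
Let $\mathcal G$ be a family of graphs of bounded degree, closed under deleting vertices in the case of the independence polynomial and under deleting edges in the case of spin systems. Let $\Omega$ be any open set of activities, respectively matrices. If $Z_G$ has no zeros with weights in $\Omega$ for any $G\in\mathcal G$, then for every compact $K\subset\Omega$ there is an FPTAS for $Z_G$ with $G\in\mathcal G$ and weights in $K$.
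\end{theorem}

Under the same hypothesis we also obtain exponential decay of correlations; see Corollary~\ref{cor:ssm}.

\subsubsection*{Motivation}
There are two standard ways to turn absence of zeros into an algorithm. The interpolation method of Barvinok \cite{Bar}, which Patel and Regts \cite{PaR} made polynomial on graphs of bounded degree, is deterministic and handles complex weights. It needs a zero-free region that joins the target to a point where the partition function is easy to compute. The method of Chen, Liu and Vigoda \cite{CLV}, which builds on \cite{AASV}, needs no easy point, but it is randomized and limited to nonnegative weights. This trade-off is pointed out in \cite{CLV}. Theorem~\ref{thm:alg} is deterministic, handles complex weights, and needs no easy point.

Related results on decay of correlations have similar restrictions. Gamarnik \cite{Gam} and Regts \cite{Reg} derive it from zero-free regions that contain an easy point, while the theory of Dobrushin and Shlosman \cite{DS} concerns real interactions on lattices. For nonnegative weights, see also \cite{CFGZZ} for deterministic algorithms based on couplings, and \cite{PRR,ShSh} for recent results deducing absence of zeros from probabilistic properties. An exact match between zeros and hardness was known for particular models, such as the matching polynomial and the ferromagnetic Ising model as a function of the field; see the survey \cite{Survey}.

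Our proof has two steps. In the first we delete vertices at random, while moving the remaining weights in such a way that ratios of partition functions keep their expected values. After a bounded time only a subcritical percolation is left, and we deduce that correlations decay. The process is a complex-weighted analogue of the field dynamics of Chen, Feng, Yin and Zhang \cite{CFYZ} and the negative-fields localization of Chen and Eldan \cite{CE}. In the second step we switch the weights on in a bounded number of sparse batches. Decay of correlations and a convexity argument show that each batch can be moved without meeting a zero.

\subsection*{Preliminaries}
We call the elements of $\Q[i]$ \emph{rational}, and the weights given to an algorithm are always rational. An FPTAS for $Z$ is a deterministic algorithm that, given $\eta\in(0,1)$, returns $\zeta$ with $Z=\zeta e^{\theta}$ for some $\theta\in\C$ with $|\theta|\le\eta$, in time polynomial in $1/\eta$ and the size of the input.

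We write $D(a,r)$ for the open disk with center $a$ and radius $r$, and
\[
W(r):=D(0,r)\cup D(1,r).
\]
For $S\subseteq V$ let $\one_S$ be its indicator vector, and let $z_S$ be obtained from $z\in\C^V$ by setting the coordinates outside $S$ to zero. A polynomial is \emph{multi-affine} if it has degree at most one in each variable. Such a polynomial is determined by its values on $\{0,1\}^V$. The ball of radius $L$ around a vertex $v$ of a graph is $B_L(v)$. If the degrees are at most $d\ge2$, then $|B_L(v)|\le d^{L+1}$.

We use two elementary estimates. If $g$ is holomorphic on the polydisk with center $z$ and radius $r$, and $|g-c|\le b$ there for a constant $c$, then
\begin{equation}\label{eq:cauchy}
\sum_u|\partial_ug(z)|\le b/r .
\end{equation}
This is Cauchy's estimate on the line $z+x\omega$, with the phases of the $\omega_u$ chosen suitably. Next, if $F$ is multi-affine and has no zeros in the polydisk with center $0$ and radius $r$, then for every set $T$ of variables
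\begin{equation}\label{eq:coeff}
\Big|\Big(\prod_{u\in T}\partial_u\Big)F(0)\Big|\le r^{-|T|}|F(0)| .
\end{equation}
Indeed, the derivative is the coefficient of $x^{|T|}$ in $F(x\one_T)$, a polynomial of degree at most $|T|$ whose roots have modulus at least $r$.

\medskip
\noindent{\bf Organization.}
Section~\ref{sec:setup} puts both models in a common framework. Section~\ref{sec:decay} proves decay of correlations, and Section~\ref{sec:path} constructs the zero-free path and the algorithm. The theorems above are proved in Section~\ref{sec:proof}, and Section~\ref{sec:conclusion} states what remains open. The appendix contains the proof of Proposition~\ref{prop:uni}.

\section{Setup}\label{sec:setup}

\subsection{Local polynomials}
Let $d\ge2$ and $0<\eps\le1/2$, and let $\Gamma$ be a finite graph on $V$ of maximum degree at most $d$. A multi-affine polynomial $P$ in $(z_v)_{v\in V}$ is \emph{local} on $\Gamma$ if $P(0)=1$ and
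\[
P(z_{S\cup T})=P(z_S)P(z_T)
\]
whenever $S,T\subseteq V$ are disjoint and no edge joins them. By multi-affinity it suffices to check this at $z=\one_V$ for all such $S,T$. We call $P$ \emph{$\eps$-stable} if it has no zeros in $W(\eps)^V$. This set consists of $2^{|V|}$ disjoint polydisks, one at each corner of the cube.

For a function $g$, let $\pi_ug$ denote the result of setting $z_u=0$. Define
\[
m_u:=\frac{\partial_uP}{P},\qquad a_u:=\frac{P}{\pi_uP},\qquad M:=1+\frac4\eps .
\]
Since $P$ is affine in $z_u$,
\begin{equation}\label{eq:a}
a_u=1+z_u\,\pi_um_u,\qquad 1/a_u=1-z_um_u .
\end{equation}

\begin{lemma}\label{lem:bounds}
Let $P$ be $\eps$-stable. On $W(\eps/2)^V$ we have $|m_v|\le2/\eps$ and $1/M\le|a_v|\le M$. On $W(\eps/4)^V$ we have $\sum_u|\partial_um_v|\le8/\eps^2\le M^2$.
\end{lemma}
\begin{proof}
Adding $x$ to $z_v$ multiplies $P$ by $1+xm_v(z)$, which must be nonzero for $|x|<\eps/2$. This bounds $m_v$. The other bounds follow from \eqref{eq:a} and \eqref{eq:cauchy}.
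\end{proof}

The next identity says that deleting a variable has the same effect on all ratios as a certain infinitesimal change of that variable.

\begin{lemma}\label{lem:identity}
Let $F$ and $P$ be multi-affine and let $g=F/P$. Wherever $P$ and $\pi_uP$ are nonzero,
\[
a_uz_u\,\partial_ug+\pi_ug-g=0 .
\]
\end{lemma}
\begin{proof}
Write $F=F_0+F_1z_u$ and $P=P_0+P_1z_u$. Then $z_u\partial_ug=z_u(F_1P_0-F_0P_1)/P^2$ and $g-\pi_ug=z_u(F_1P_0-F_0P_1)/(P_0P)$.
\end{proof}

\subsection{From partition functions to stable polynomials}
For the independence polynomial we take $\Gamma=G$, and for a spin system we take $\Gamma$ to be the line graph of $G$. We put, respectively,
\begin{equation}\label{eq:P}
P(z):=Z_G\big((z_v\lambda_v)_{v}\big),\qquad
P(z):=q^{-|V(G)|}Z_G\big((J+z_e(A_e-J))_{e}\big).
\end{equation}
Both polynomials are local on $\Gamma$. Their value at the all-ones vector gives the partition function, and $P(\one_T)$ can be computed with $2^{O(|T|)}$ arithmetic operations.

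The hypothesis of Theorem~\ref{thm:alg} says that $P(z)\neq0$ if each coordinate is near $1$ or equal to $0$. We now allow coordinates near $0$ as well.

\begin{lemma}\label{lem:stable}
In either model, let $K$ be a compact subset of an open set $\Omega$ of weights, and let $\Delta\in\N$. There is a rational $\eps\in(0,1/2]$ with the following property. Let $G$ have maximum degree at most $\Delta$ and weights in $K$. Let $z$ have all coordinates in $W(\eps)$, and let $S$ be the set of vertices, respectively edges, whose coordinate lies in $D(0,\eps)$. If $Z_{G\setminus S}$ has no zeros with weights in $\Omega$, then $P(z)\ne0$.
\end{lemma}
\begin{proof}
We restore the elements of $S$ one by one, using up a separate group of auxiliary variables for each.

For the independence polynomial, take a variable $h_{uv}$ for each ordered pair of adjacent vertices, and give $u$ the activity $\mu_u=z_u\lambda_u\prod_{v\sim u}(1+h_{uv})$. Fix $r\in(0,1)$ so small that $\mu_u\in\Omega$ for $u\notin S$ whenever $\eps\le r$ and all $|h_{uv}|<r$. We claim that for every $T\subseteq S$ the graph $H=G\setminus(S\setminus T)$ satisfies $Z_H(\mu)\ne0$, provided that all $|h_{uv}|<r$ and that $h_{uv}=0$ for $v\in T$. For $T=\emptyset$ this is the hypothesis.

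Assume the claim for $T$ and let $v\in S\setminus T$. Let $F$ be $Z_H(\mu)$ as a function of the variables $h_{uv}$ with $u\sim v$, all others being fixed. It is multi-affine and has no zeros in the polydisk of radius $r$. When these variables vanish, the partition function of $H$ with $v$ restored equals $F(0)+\mu_vF(-1,\dots,-1)$. By \eqref{eq:coeff} we have $|F(-1,\dots,-1)|\le(1+1/r)^\Delta|F(0)|$, while $|\mu_v|\le2^\Delta\eps|\lambda_v|$. So the claim holds for $T\cup\{v\}$ if $\eps$ is small in terms of $r,\Delta,K$. Now take $T=S$ and $h=0$.

For a spin system, take a variable $h_{e,u,i}$ for each $e\in S$, each endpoint $u$ of $e$ and each spin $i$, and multiply the weight of $\sigma$ by $\prod_{e,u}(1+h_{e,u,\sigma_u})$. In $G\setminus S$, the factors at a vertex that is not isolated can be absorbed into the matrix of an incident edge, and an isolated vertex contributes a factor close to $q$. So for some $r>0$ depending only on $q,\Delta,K,\Omega$, the partition function of $G\setminus S$ is nonzero when $\eps\le r$ and all $|h_{e,u,i}|<r$. Argue by induction as before. If $F$ is the current partition function, viewed as a function of the variables belonging to $e=(u,v)$, then restoring $e$ and setting these variables to zero gives
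\[
F(0)+z_e\sum_{i,j}(A_e(i,j)-1)\,\frac{\partial^2F}{\partial h_{e,u,i}\,\partial h_{e,v,j}}(0).
\]
By \eqref{eq:coeff} this is nonzero for small $\eps$.
\end{proof}

\section{Decay of correlations by random deletion}\label{sec:decay}
In this section $d$ and $\eps$ are fixed, and $P$ is local and $\eps$-stable. Our aim is the following statement.

\begin{proposition}\label{prop:decay}
For every $\eta>0$ there is $L=L(d,\eps,\eta)$ such that $|m_v(z)-m_v(z')|\le\eta$ whenever $z,z'\in W(\eps/2)^V$ satisfy $z_u=z'_u\in\{0,1\}$ for all $u\in B_L(v)$.
\end{proposition}

\subsection{Three estimates on the oscillation}
Put $\rho_0:=\eps/32$, so that $e^w\in D(1,\eps/4)$ for $|w|\le4\rho_0$. For $X\subseteq V$ and $0\le\rho\le2\rho_0$, let $\omega_L(v,X,\rho)$ be the supremum of $|m_v(z)-m_v(z')|$ over all $z,z'\in W(\eps/2)^V$ such that, for $u\in B_L(v)$,
\begin{equation}\label{eq:admissible}
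z_u=z'_u=\begin{cases}e^{w_u}\text{ with }|w_u|\le\rho,&u\in X,\\ 0,&u\notin X.\end{cases}
\end{equation}
This quantity is nonincreasing in $L$ and nondecreasing in $\rho$. By Lemma~\ref{lem:bounds} it is at most $M$ and it is continuous in $\rho$.

\begin{lemma}\label{lem:easy}
\begin{itemize}
\item[(i)] We have $\omega_L(v,X,\rho)=0$ unless $\Gamma$ contains a path $v,v_1,\dots,v_L$ of distinct vertices with $v_1,\dots,v_L\in X$.
\item[(ii)] We have $\omega_L(v,X,2\rho_0)^2\le M\,\omega_L(v,X,\rho_0)$.
\end{itemize}
\end{lemma}
\begin{proof}
If there is no such path, then the component $T$ of $v$ in $\Gamma[X\cup\{v\}]$ lies in $B_{L-1}(v)$. Both $z$ and $z'$ vanish on the neighbors of $T$ outside $T$. Locality gives $m_v(z)=m_v(z_T)=m_v(z')$, which proves (i).

For (ii), take $z,z'$ as in \eqref{eq:admissible} with $\rho=2\rho_0$, and replace each $w_u$ by $xw_u$. Then $m_v(z)-m_v(z')$ becomes a holomorphic function of $x$. It is bounded by $M$ for $|x|\le2$ and by $\omega_L(v,X,\rho_0)$ for $|x|\le1/2$. Apply Hadamard's three-circle theorem at $x=1$.
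\end{proof}

The third estimate compares $X$ with its random subsets. Let $X^s$ be obtained from $X$ by keeping each element independently with probability $e^{-s}$.

\begin{lemma}\label{lem:key}
Let $C:=4M^4$. If $\ell<L$, $\rho,\tau\ge0$ and $\rho+M\tau\le2\rho_0$, then
\begin{multline*}
\omega_L(v,X,\rho)\le\E\,\omega_L(v,X^\tau,\rho+M\tau)\\
+C\int_0^\tau\E\Big[\omega_\ell(v,X^s,\rho+Ms)+\max_{u\in B_\ell(v)}\omega_{L-\ell}(u,X^s,\rho+Ms)\Big]ds .
\end{multline*}
\end{lemma}
\begin{proof}
Let $B=B_L(v)$ and take $z,z'$ as in \eqref{eq:admissible}. Freeze the variables outside $B$ at their values in $z$, and regard $m_u,a_u$ for $u\in B$ as functions of the variables in $B$. Define $m'_u,a'_u$ in the same way from $z'$. Consider the operators
\[
\mathcal L:=\sum_{u\in B}(a_uz_u\partial_u+\pi_u-1),\qquad
\mathcal L':=\sum_{u\in B}(a'_uz_u\partial_u+\pi_u-1).
\]
Lemma~\ref{lem:identity} gives $\mathcal Lm_v=0$ and $\mathcal L'm'_v=0$. Hence $g:=m_v-m'_v$ satisfies
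\begin{equation}\label{eq:Lg}
\mathcal Lg=(\mathcal L'-\mathcal L)m'_v=\sum_{u\in B}(a'_u-a_u)\,z_u\,\partial_um'_v .
\end{equation}

Define a random process $\xi(s)\in\C^B$ starting from the common restriction of $z$ and $z'$. Each $u\in X$ has an independent exponential clock of rate $1$, and $\xi_u$ jumps to $0$ when this clock rings. Between jumps the process solves $\dot\xi_u=\xi_u\,a_u(\xi)$. Take $X^s$ to be the set of elements whose clocks have not rung by time $s$. Since $|a_u|\le M$ on $W(\eps/2)^B$, the process exists up to time $\tau$, and $\xi(s)$ has the form \eqref{eq:admissible} with $X^s$ and $\rho+Ms$ in place of $X$ and $\rho$. In particular $\xi(s)\in W(\eps/4)^B$.

The generator of this process acts on holomorphic functions as $\mathcal L$; note that the summand for $u$ vanishes when $\xi_u=0$. Dynkin's formula gives
\[
g(\xi(0))=\E\,g(\xi(\tau))-\int_0^\tau\E\,(\mathcal Lg)(\xi(s))\,ds .
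\]
By definition $|g(\xi(\tau))|\le\omega_L(v,X^\tau,\rho+M\tau)$. It remains to bound \eqref{eq:Lg} at $\xi(s)$.

For $u\in B_\ell(v)$ we use the identity $a'_u-a_u=a_ua'_uz_u(m'_u-m_u)$, which follows from \eqref{eq:a}. Since $B_{L-\ell}(u)\subseteq B$, we have $|m'_u-m_u|\le\omega_{L-\ell}(u,X^s,\rho+Ms)$. By Lemma~\ref{lem:bounds} these terms together contribute at most
\[
4M^4\max_{u\in B_\ell(v)}\omega_{L-\ell}(u,X^s,\rho+Ms).
\]
For $u\in B\setminus B_\ell(v)$ we use $|(a'_u-a_u)z_u|\le4M$. Moving all these coordinates by less than $\eps/4$ changes $m'_v$ by at most $\omega_\ell(v,X^s,\rho+Ms)$. By \eqref{eq:cauchy} these terms therefore contribute at most $4M^2\omega_\ell(v,X^s,\rho+Ms)$. Taking the supremum over $z,z'$ proves the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:decay}}
Call $t\ge0$ \emph{good} if
\[
\lim_{L\to\infty}\ \sup\ \E\,\omega_L(v,X^t,2\rho_0)=0 .
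\]
Here and below, the supremum runs over all graphs $\Gamma$ of maximum degree at most $d$, all local $\eps$-stable $P$, and all $v$ and $X$. It suffices to show that $0$ is good.

By Lemma~\ref{lem:easy}(i) the expectation is at most $M(de^{-t})^L$, so every $t>\log d$ is good. Put $\tau:=\min\{\rho_0/M,\,1/(4C)\}$. We will show that $t\ge0$ is good whenever $t+\tau$ is good, which finishes the proof in finitely many steps.

Assume that $t+\tau$ is good. For $s\in[0,\tau]$ and $b\ge0$ define
\[
F_L(s,b):=\sup\ \E\big(\omega_L(v,X^{t+s},\rho_0+Ms)-b\big)_+ .
\]
This is at most $M$. It is measurable in $s$, being a supremum of continuous functions. By assumption $F_L(\tau,0)\to0$ as $L\to\infty$. Call $b$ \emph{admissible} if $F_L(s,b)\to0$ for every $s\in[0,\tau]$. Clearly $b=M$ is admissible.

Suppose that $b$ is admissible. Apply Lemma~\ref{lem:key} to the set $X^{t+s}$, the radius $\rho_0+Ms$ and the time $\tau-s$. Bound each oscillation $\omega$ in the integrand by $b+(\omega-b)_+$, and bound the maximum of the excesses by their sum. The two terms $b$ contribute at most $2C\tau b\le b/2$. Taking the expectation over $X^{t+s}$ gives
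\[
F_L(s,b/2)\le F_L(\tau,0)+C\int_s^\tau\Big(F_\ell(s',b)+d^{\ell+1}F_{L-\ell}(s',b)\Big)ds' .
\]
Let first $L\to\infty$ and then $\ell\to\infty$. Dominated convergence shows that $b/2$ is admissible.

Thus arbitrarily small $b>0$ are admissible. Taking $s=0$ we obtain $\sup\E\,\omega_L(v,X^t,\rho_0)\to0$. By Lemma~\ref{lem:easy}(ii) and Jensen's inequality the same holds with $2\rho_0$ in place of $\rho_0$. So $t$ is good. \qed

\section{A zero-free path}\label{sec:path}

\subsection{Filling in the cube}
We first show that if the logarithmic derivatives are small near the corners of the cube, then the whole cube is zero-free.

\begin{lemma}\label{lem:convex}
Let $0<r\le1/2$, and let $Q$ be a multi-affine polynomial in $(t_v)_{v\in S}$ without zeros in $W(r)^S$. Suppose that the functions $b_v:=\pi_v(\partial_vQ/Q)$ satisfy $|b_v|\le r/40$ on $W(r)^S$. Then $Q$ has no zeros in $N^S$, where $N$ is the open $r/2$-neighborhood of $[0,1]$ in $\C$.
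\end{lemma}
\begin{proof}
We show by induction on $T\subseteq S$ that $Q\ne0$ and all $|b_u|\le r/40$ on $(N\cup W(r))^T\times W(r)^{S\setminus T}$. To add $v$ to $T$, fix the other coordinates. The function $b_v$ does not depend on $t_v$, and $Q=(1+b_vt_v)\pi_vQ$ is nonzero for $|t_v|\le2$.

Let $u\ne v$. As a function of $x=t_v$, the quantity $b_u$ has the form $(c+c'x)/(1+bx)$, where $b$ is the value of $b_v$ at $t_u=0$. So $b_u$ is an affine function of $\psi(x):=x/(1+bx)$. As $|b|\le r/40$, we have $|\psi(x)-x|\le r/5$ for $|x|\le2$. Therefore, for every $\theta\in\C$ with $|\theta|=1$,
\[
\sup_{x\in N}\Re(\theta\psi(x))\le(\Re\theta)_++\frac r2+\frac r5<(\Re\theta)_++r-\frac r5\le\sup_{x\in W(r)}\Re(\theta\psi(x)).
\]
Hence $\psi(N)$ lies in the closed convex hull of $\psi(W(r))$. The bound $|b_u|\le r/40$ thus extends from $t_v\in W(r)$ to $t_v\in N$.
\end{proof}

\subsection{Rescaling the variables}
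The logarithmic derivatives of $P$ are not small. By Proposition~\ref{prop:decay}, however, they are almost constant as long as only distant variables move. We can then cancel them by a M\"obius change of each coordinate.

\begin{theorem}\label{thm:path}
For all $d$ and $\eps$ there are $L\in\N$ and $\delta>0$ such that the following holds. Let $P$ be local and $\eps$-stable. Partition $V$ into sets $S_1,\dots,S_\kappa$ so that distinct vertices in the same set have distance greater than $L$. Put $V_j:=S_1\cup\dots\cup S_j$ and $V_0:=\emptyset$. For $v\in S_j$ put
\[
Y_v:=V_{j-1}\cap B_L(v),\qquad k_v:=\frac{P(\one_{Y_v\cup\{v\}})}{P(\one_{Y_v})}.
\]
Let $Q$ be the multi-affine polynomial with $Q(\one_T)=P(\one_T)/\prod_{v\in T}k_v$ for all $T\subseteq V$. Then $Q$ is local, and it has no zeros at $\ell^\infty$-distance less than $\delta$ from the polygonal path through $0=\one_{V_0},\one_{V_1},\dots,\one_{V_\kappa}=\one_V$.
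\end{theorem}
\begin{proof}
Locality follows from the values of $Q$ at the corners. We have
\begin{equation}\label{eq:change}
Q(t)=P(z)\prod_{v\in V}\Big(1-t_v+\frac{t_v}{k_v}\Big),\qquad z_v=\frac{t_v}{k_v(1-t_v)+t_v},
\end{equation}
since both sides are multi-affine in $t$ and agree at the corners. Lemma~\ref{lem:bounds} gives $1/M\le|k_v|\le M$. So there is $r=r(\eps)\in(0,1/8]$ such that for $t_v\in W(4r)$ the factor $1-t_v+t_v/k_v$ is nonzero and $z_v\in W(\eps/2)$. In particular $Q$ is $4r$-stable. Take $L$ from Proposition~\ref{prop:decay} with $\eta=r/(80M)$, and put $\delta:=r^3/40$.

Since $k_v=1+m_v(\one_{Y_v})$, differentiating \eqref{eq:change} at $t_v=0$ gives
\[
b_v(t):=\Big(\pi_v\frac{\partial_vQ}{Q}\Big)(t)=\frac{(\pi_vm_v)(z)-m_v(\one_{Y_v})}{k_v}.
\]
Fix $j$. Suppose that the coordinates of $t$ in $S_j$ lie in $W(r)$, and that the others agree with $\one_{V_{j-1}}$. If $v\in S_j$, then $v$ is the only element of $S_j$ in $B_L(v)$. So $z$, with $z_v$ replaced by $0$, agrees with $\one_{Y_v}$ on $B_L(v)$. Proposition~\ref{prop:decay} gives $|b_v|\le r/80$.

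Now move the coordinates outside $S_j$ by less than $\delta$. By Lemma~\ref{lem:bounds} applied to $Q$, this changes $b_v$ by at most $\delta/(2r^2)=r/80$. With these coordinates fixed, Lemma~\ref{lem:convex} applies to $Q$ as a polynomial in the variables of $S_j$. As $\delta<r/2$, this shows that $Q$ has no zeros at distance less than $\delta$ from the $j$th segment of the path.
\end{proof}

\subsection{Interpolation along the path}
From here on we follow Barvinok \cite{Bar} and Patel and Regts \cite{PaR}.

\begin{theorem}\label{thm:fptas}
Fix $d$ and $\eps$. Consider inputs that specify a graph $\Gamma$ of maximum degree at most $d$ and a local $\eps$-stable polynomial $P$ with rational coefficients, in such a way that $P(\one_T)$ can be computed in time $2^{O(|T|)}$ times a polynomial in the size of the input. Then there is an FPTAS for $P(\one_V)$.
\end{theorem}
\begin{proof}
Let $n=|V|$. Greedy coloring gives a partition as in Theorem~\ref{thm:path} with $\kappa=d^{L+1}$ classes, some possibly empty. We compute the $k_v$ directly. It then suffices to approximate $Q(\one_V)$.

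On the path, the coordinates in $S_j$ all equal $\min\{1,(\kappa x-j+1)_+\}$, where $x$ runs over $[0,1]$. Approximate these $\kappa$ functions within $\delta/4$ by polynomials that vanish at $0$ and equal $1$ at $1$. On a thin complex neighborhood of $[0,1]$, the resulting curve stays at distance less than $\delta/3$ from the path. For every neighborhood of $[0,1]$ there is a polynomial that fixes $0$ and $1$ and maps some disk $|x|\le\beta$ with $\beta>1$ into this neighborhood \cite[Lemma 2.2.3]{Bar}. Compose with it, and perturb the coefficients to make them rational while keeping the values at $0$ and $1$. We obtain a polynomial curve $t(x)\in\C^V$ with
\begin{equation}\label{eq:curve}
t(0)=0,\qquad t(1)=\one_V,\qquad t(x)\text{ within $\delta/2$ of the path for }|x|\le\beta .
\end{equation}
The number $\beta$ and the $\kappa$ coordinate polynomials depend only on $d$ and $\eps$.

The polynomial $f(x):=Q(t(x))$ has degree $O(n)$, satisfies $f(0)=1$, and has no zeros in $|x|\le\beta$. Factoring $f$ shows that the Taylor polynomial of $\log f$ of order $\ell$ at $0$ approximates $\log f(1)$ with error at most $\beta^{-\ell}\deg(f)/(\beta-1)$. So for accuracy $\eta$ it suffices to take $\ell=O(\log(2n/\eta))$.

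To compute this Taylor polynomial, define for $T\subseteq V$ the formal power series
\[
\Phi_T(t):=\sum_{Y\subseteq T}(-1)^{|T\setminus Y|}\log Q(t_Y).
\]
It consists of the monomials of $\log Q(t)$ whose set of variables is exactly $T$. Hence $\log f(x)=\sum_T\Phi_T(t(x))$ and $\Phi_T(t(x))=O(x^{|T|})$. By locality $\Phi_T=0$ unless $\Gamma[T]$ is connected. A connected set of size at most $\ell$ is the vertex set of a walk of length less than $2\ell$. So there are at most $nd^{O(\ell)}$ such sets, and they can be listed in polynomial time. For each of them we compute $\Phi_T(t(x))$ modulo $x^{\ell+1}$ exactly from the values $Q(\one_Y)$ with $Y\subseteq T$. This takes time $2^{O(\ell)}$ times a polynomial in the size of the input, as required.
\end{proof}

The path also improves Proposition~\ref{prop:decay} to an exponential rate at the corners. For the independence polynomial the ratios below have the form $Z_{H-v}/Z_H$ with $H$ an induced subgraph, so this is strong spatial mixing with complex activities. The argument follows Regts \cite{Reg}.

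\begin{corollary}\label{cor:ssm}
There are $c>0$ and $\beta>1$, depending only on $d$ and $\eps$, with the following property. If $P$ is local and $\eps$-stable, and $X,X'\subseteq V\setminus\{v\}$ agree on $B_\ell(v)$, then
\[
\left|\frac{P(\one_X)}{P(\one_{X\cup\{v\}})}-\frac{P(\one_{X'})}{P(\one_{X'\cup\{v\}})}\right|\le c\beta^{-\ell}.
\]
\end{corollary}
\begin{proof}
The ratios are bounded by $M$, so we may assume that $\ell\ge L$. Apply Theorem~\ref{thm:path} to $P(z_{X\cup\{v\}})$ and to $P(z_{X'\cup\{v\}})$, using the same partition and the same curve \eqref{eq:curve}. The constants $k_u$ agree for $u\in B_{\ell-L}(v)$, so the resulting polynomials $Q,Q'$ agree on vectors supported in that ball. The monomials of $\log Q$ and $\log Q'$ have connected supports. Hence
\[
\Big(\frac{\partial_vQ}{Q}-\frac{\partial_vQ'}{Q'}\Big)(t(x))
\]
vanishes to order at least $\ell-L$ at $x=0$. As in Lemma~\ref{lem:bounds}, it is bounded by $4/\delta$ for $|x|\le\beta$. By the Schwarz lemma its modulus at $x=1$ is at most $4\beta^{L-\ell}/\delta$. Finally, $(\partial_vQ/Q)(\one_V)=1-k_vP(\one_X)/P(\one_{X\cup\{v\}})$, and likewise for $Q'$, with $|k_v|\ge1/M$.
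\end{proof}

\section{Proofs of Theorems~\ref{thm:hc}, \ref{thm:spin} and \ref{thm:alg}}\label{sec:proof}

\subsection{The algorithms}
\begin{proof}[Proof of Theorem~\ref{thm:alg} and Theorem~\ref{thm:hc}(i)]
By Lemma~\ref{lem:stable}, the polynomials \eqref{eq:P} with $G\in\mathcal G$ and weights in $K$ are all $\eps$-stable for one $\eps>0$. So Theorem~\ref{thm:fptas} applies. Theorem~\ref{thm:hc}(i) is a special case.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spin}(i)]
Theorem~\ref{thm:alg} applies to the family of graphs with no $\Delta$-regular component. Since $Z_G$ is a product over components, it remains to treat a connected $\Delta$-regular graph $G$. Let $P$ be as in \eqref{eq:P}, with $d=2\Delta$. No proper spanning subgraph of $G$ has a $\Delta$-regular component. So by Lemma~\ref{lem:stable}, $P(z)\ne0$ for all $z\in W(\eps)^E$ having at least one coordinate in $D(0,\eps)$.

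Fix an edge $e$, and let $\widetilde P$ be obtained from $P$ by substituting $\eps z_e/2$ for $z_e$. Then $\widetilde P$ is local and $\eps$-stable, and so is $\pi_fP$ for every edge $f$. We have
\begin{equation}\label{eq:regular}
\frac{P(\one_E)}{P(\one_{E\setminus\{e\}})}=1+m_e(\one_{E\setminus\{e\}})
=1+\frac2\eps\left(\frac{\widetilde P(\one_E)}{P(\one_{E\setminus\{e\}})}-1\right).
\end{equation}
Theorem~\ref{thm:fptas} approximates both $\widetilde P(\one_E)$ and $P(\one_{E\setminus\{e\}})$, whose quotient has modulus at most $M$. So we can approximate \eqref{eq:regular} additively, and it suffices to bound it away from zero.

For every $f\ne e$, Lemma~\ref{lem:bounds} applied to $\pi_fP$ gives $|1+m_e(\one_{E\setminus\{e,f\}})|\ge1/M$. Apply Proposition~\ref{prop:decay} to $\widetilde P$ with $\eta=\eps/(4M)$. If there is an edge $f\notin B_L(e)$, it follows that \eqref{eq:regular} has modulus at least $1/(2M)$. If there is none, then $G$ has bounded size and we compute $Z_G(A)$ exactly.
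\end{proof}

\subsection{Hardness for the independence polynomial}
By \cite[Theorem 1]{BGGS}, approximating the univariate $|Z_G(\mu)|$ within a factor $1.01$ is \#P-hard on graphs of maximum degree at most $3$, for every rational $\mu$ outside
\[
[0,\infty)\cup\{z/(1-z)^3: |z|\le1/2\}.
\]
We fix $\mu=5i$, and we may assume that $G$ has no isolated vertices. In both reductions we replace each edge of $G$ by one of finitely many fixed gadgets with rational weights in $\Omega$. The new partition function will be $Z_G(\mu)$ times a known nonzero number. Taking $100$ disjoint copies of the instance then turns a factor $2$ into a factor less than $1.01$.

If $Z_{G-v}(\lambda)\ne0$, define the \emph{ratio} $R_{G,v}:=Z_G(\lambda)/Z_{G-v}(\lambda)-1$. Let $v_1,\dots,v_k$ be the neighbors of $v$, and put $G_i=G\setminus\{v,v_1,\dots,v_i\}$. If all $Z_{G_i}(\lambda)$ are nonzero, then
\begin{equation}\label{eq:rec}
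R_{G,v}=\frac{\lambda_v}{\prod_{i=1}^k(1+R_{G_{i-1},v_i})};
\end{equation}
see \cite[Lemma 2.2]{PR}. For a rooted tree $T$ we have $Z_T=\prod_u(1+R_u)$, where $R_u$ is the ratio at $u$ of the subtree below $u$, provided that these ratios are defined. The following consequence is well known \cite{SS,W}.

\begin{lemma}\label{lem:tree}
If a graph of maximum degree at most $\Delta$ has a zero with activities in $\Omega$, then so does a tree of maximum degree at most $\Delta$.
\end{lemma}
\begin{proof}
Take such a graph $G$ with the fewest vertices. Then $R_{G,v}=-1$ for every $v$, and all ratios of proper induced subgraphs are defined and differ from $-1$. Unfolding \eqref{eq:rec} gives a rooted tree of maximum degree at most $\Delta$, with activities in $\Omega$, in which $R_u=-1$ exactly when $u$ is the root.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hc}(ii)]
A \emph{gadget} is a rooted tree $(H,v)$ of maximum degree at most $\Delta$, with rational activities in $\Omega$ and $Z_{H-v}\ne0$. Suppose that its ratio $R$ differs from $-1$. Joining $v$ by an edge to a vertex of another graph then has the effect of dividing the activity of that vertex by $1+R$, and multiplying the partition function by $Z_H\ne0$.

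Let $T$ be a smallest tree of maximum degree at most $\Delta$ with a zero, and let $v$ be a vertex of degree at most $1$. Then $R_{T,v}=c\lambda_v=-1$, where $c$ depends continuously on the other activities and not on $\lambda_v$. Perturb the other activities to rational values, keeping $Z_{T-v}\ne0$ and $-1\in c\,\Omega$. By varying $\lambda_v$ we see that every rational number close to $-1$ is the ratio of a gadget whose root has degree at most $1$.

As in \cite{BGGS}, we pass from here to large ratios and then to all ratios. Fix a rational $\lambda_0\in\Omega\setminus\{0,2\mu\}$. Attaching one of these gadgets to a new root of activity $\lambda_0$ gives the ratio $\lambda_0/(1+R)$, which can be any rational number of sufficiently large modulus. Now attach to a new root one gadget with ratio $R_1$ close to $-1$ and one with large ratio $R_2$. The resulting ratio $\lambda_0/((1+R_1)(1+R_2))$ can be any nonzero rational number, and the root has degree $2$. By attaching such a gadget, we can change the activity of a vertex of degree at most $2$ from $\lambda_0$ to any other nonzero rational value.

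Let $G$ have maximum degree at most $3$. Give each vertex $u$ the activity $\lambda_0$ and select one edge at $u$. For an edge $e=uv$, put $s_u=\mu/\lambda_0$ if $e$ is selected at $u$ and $s_u=1$ otherwise, and define $s_v$ likewise. The number $\gamma=1-s_u-s_v$ is nonzero by the choice of $\lambda_0$. Replace $e$ by a path from $u$ to $v$ with three internal vertices, and use gadgets to give these the activities $\gamma/s_u$, $-1$, $\gamma/s_v$. The internal vertices contribute
\[
\frac{\gamma}{s_us_v},\qquad \frac{\gamma}{s_v},\qquad\frac{\gamma}{s_u},\qquad 0
\]
when the independent set contains neither endpoint, only $u$, only $v$, or both, respectively. These numbers are proportional to $1,s_u,s_v,0$. So the new partition function is a known nonzero multiple of $Z_G(\mu)$.
\end{proof}

\subsection{Hardness for spin systems}
\begin{proof}[Proof of Theorem~\ref{thm:spin}(ii)]
Among the connected graphs of maximum degree at most $\Delta$ that are not $\Delta$-regular and have a zero with weights in $\Omega$, let $H$ have the fewest edges. It has at least one edge. Let $v$ have degree less than $\Delta$ and let $e$ be an edge at $v$. We write $e=(v,w)$; the other orientation is treated in the same way. Let $F_{ij}$ be the contribution to $Z_{H-e}$ of the configurations with $\sigma_v=i$ and $\sigma_w=j$. At the zero we have $\sum F_{ij}A_e(i,j)=0$, while $\sum F_{ij}\ne0$ by minimality.

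Each $F_{ij}$ is a nonzero polynomial in the entries of the other matrices. Perturb these to rational matrices such that all $F_{ij}\ne0$ and the hyperplane $\sum F_{ij}A_e(i,j)=0$ still meets $\Omega$. The linear map sending $A_e$ to the vector $y$ with $y_i=\sum_jF_{ij}A_e(i,j)$ is now surjective. Since $q\ge2$, we can choose a rational $A_e\in\Omega$ with $y\ne0$ and $\sum_iy_i=0$.

Join a vertex $x$ of another graph to $v$ by an edge $(x,v)$ with matrix $J+B$. This multiplies the weight of spin $i$ at $x$ by $((J+B)y)_i=(By)_i$. Every sufficiently small $B$ is allowed. So at a vertex of degree at most $2$ we can impose arbitrary rational spin weights, up to a nonzero scalar.

For a $2\times2$ matrix $N$, let $\widehat N$ be the $q\times q$ matrix obtained by repeating its last row and column. Let $\mathcal N$ be the set of invertible rational $2\times2$ matrices with entries in $D(1,r)$, where $r$ is so small that $\widehat N\in\Omega$ for all $N\in\mathcal N$. Take a path with edge matrices $\widehat N_0,\dots,\widehat N_k$, where $N_i\in\mathcal N$, and impose weights supported on the spins $1,2$ at its internal vertices. Up to a nonzero scalar, the path acts on its endpoints as an edge with matrix $\widehat X$, where
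\begin{equation}\label{eq:word}
X=N_0D_1N_1\cdots D_kN_k
\end{equation}
and the $D_i$ are arbitrary invertible rational diagonal matrices.

We claim that every $X\in\mathrm{GL}_2(\Q[i])$ has this form. Let $\mathcal S$ be the semigroup generated by $\mathcal N$ and these diagonal matrices. It is a group, because
\[
\begin{pmatrix}a&b\\c&d\end{pmatrix}^{-1}=\frac1{ad-bc}\begin{pmatrix}1&0\\0&-1\end{pmatrix}\begin{pmatrix}d&b\\c&a\end{pmatrix}\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
Fix $N\in\mathcal N$. Every rational $U$ close to the identity equals $(UN)N^{-1}$ and so lies in $\mathcal S$. Taking powers, we find all elementary matrices in $\mathcal S$. Thus $\mathcal S=\mathrm{GL}_2(\Q[i])$, and $X=N(N^{-1}XN^{-1})N$ can be written as in \eqref{eq:word}.

Let $G$ have maximum degree at most $3$, and select one edge at each vertex. Replace each edge $uv$ by a path that realizes
\[
X=D_u\begin{pmatrix}0&1\\1&1\end{pmatrix}D_v ,
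\]
where $D_u=\mathrm{diag}(\mu,1/(q-1))$ if the edge is selected at $u$, $D_u$ is the identity otherwise, and likewise for $D_v$. The vertices of $G$ with spin $1$ must form an independent set, and each has weight $\mu$. The other $q-1$ spins at a vertex have total weight $1$. So the new partition function is a known nonzero multiple of $Z_G(\mu)$.
\end{proof}

\section{Concluding remarks and questions}\label{sec:conclusion}
Theorem~\ref{thm:fptas} uses only locality and multi-affinity. It therefore applies also to constraints of higher arity, Holant problems and tensor networks with bounded domain, arity and degree. It suffices that the factors are bounded, and that there are no zeros when each factor varies in fixed neighborhoods of its given value and of the constant function $1$.

Our dichotomies concern weights that may vary from site to site within an open set. They do not settle the problem in which all activities are exactly equal, nor the connectedness conjecture of \cite{dB}. They do reduce the algorithmic half of that problem to a local question.

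\begin{question}
Let $\lambda\notin\overline{\mathcal Z_\Delta}$. Does $\lambda$ have a neighborhood in which the multivariate independence polynomials of graphs of maximum degree at most $\Delta$ have no zeros?
\end{question}

By Proposition~\ref{prop:uni}, the connectedness conjecture implies a positive answer. By Theorem~\ref{thm:hc}, a positive answer gives an FPTAS at every rational $\lambda\notin\overline{\mathcal Z_\Delta}$, whether or not the conjecture holds.

The proof of Proposition~\ref{prop:decay} takes limits, and we have not extracted a bound on $L$ from it.

\begin{question}
How does the best exponent in the running time of Theorem~\ref{thm:fptas} depend on $d$ and $\eps$?
\end{question}

\appendix
\section{The univariate zero-free region, and Proposition~\ref{prop:uni}}
All trees in this appendix have maximum degree at most $\Delta$. By Lemma~\ref{lem:tree} it suffices to exclude zeros of trees. If all $|\lambda_u|\le1/(4\Delta)$, then \eqref{eq:rec} shows by induction that all ratios have modulus at most $1/(2\Delta)$. This settles the point $0$. From now on let $\lambda_0\in\mathcal U_\Delta\setminus\{0\}$. The constants $C_i$ below depend only on $\lambda_0$ and $\Delta$.

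The univariate ratios of rooted trees omit $0,-1,\infty$ on $\mathcal U_\Delta\setminus\{0\}$ and are bounded near $0$. As observed in \cite{dB}, they thus form a normal family on $\mathcal U_\Delta$ by Montel's theorem. Every limit function vanishes at $0$, so by Hurwitz's theorem it omits $-1$ and $\infty$. Hence $R_{T,v}$ and $1/(1+R_{T,v})$ are bounded on compact subsets of $\mathcal U_\Delta$, uniformly in $(T,v)$. By \eqref{eq:rec}, the values $R_{T,v}(\lambda_0)$ are also bounded away from $0$.

\begin{lemma}\label{lem:influence}
When all activities equal $\lambda_0$, every rooted tree $(T,v)$ satisfies
\[
\sum_{u\ne v}\Big|\frac{\partial\log R_{T,v}}{\partial\log\lambda_u}\Big|\le C_1 .
\]
\end{lemma}
\begin{proof}
Join $0$ to $\lambda_0$ by a path in $\mathcal U_\Delta$. As in the proof of Theorem~\ref{thm:fptas}, we obtain a polynomial $\varphi$ with $\varphi(0)=0$ and $\varphi(1)=\lambda_0$ that maps a disk $|x|\le\beta$ with $\beta>1$ into $\mathcal U_\Delta$. For $X\subseteq V(T)\setminus\{v\}$ write
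\[
R_{T\setminus X,v}(\varphi(x))=\sum_kc_k(X)x^k .
\]
Then $|c_k(X)|\le C_2\beta^{-k}$. The Taylor expansion of the multivariate ratio at $0$ shows that $c_k(X)$ is a polynomial of degree at most $k$ in the entries of $\one_X$.

We symmetrize, in the manner of Nisan and Szegedy \cite{NS}. Let $X$ contain each element of a set $S$ independently with probability $p$. Then $\E\,c_k(X)$ is a polynomial in $p$ of degree at most $k$, bounded by $C_2\beta^{-k}$ on $[0,1]$. Markov's inequality for its derivative at $p=0$ gives
\[
\Big|\sum_{u\in S}\big(c_k(\{u\})-c_k(\emptyset)\big)\Big|\le2k^2C_2\beta^{-k}.
\]
Choosing $S$ according to the signs of the real and imaginary parts, we obtain $\sum_{u\ne v}|c_k(\{u\})-c_k(\emptyset)|\le8k^2C_2\beta^{-k}$. Summing over $k$ shows that $\sum_{u\ne v}|R_{T,v}-R_{T-u,v}|$ is uniformly bounded at $\lambda_0$. Finally, Lemma~\ref{lem:identity} with denominator $Z_{T-v}$ gives
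\[
\lambda_u\,\partial_uR_{T,v}=\frac{R_{T,v}-R_{T-u,v}}{1+R_{T-v,u}},
\]
and the bounds preceding the lemma finish the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:uni}]
Give each vertex $u$ an activity $\lambda_0e^{h_u}$ with $|h_u|\le\delta^2$, where $\delta>0$ will be small. We show by induction on the size of a rooted tree that its ratio equals $Re^y$ with $|y|\le\delta$, where $R$ is the ratio at $h=0$. For small $\delta$ this excludes the value $-1$, so that all ratios are defined and no tree has a zero.

Let $(T,v)$ be a rooted tree, and let $R_u$ denote the ratios of its subtrees at $h=0$. In terms of the exponents, \eqref{eq:rec} reads
\[
y_u=h_u-\sum_{w\text{ child of }u}\log\frac{1+R_we^{y_w}}{1+R_w}.
\]
By Lemma~\ref{lem:influence} there is a level $1\le\ell\le4C_1+1$, possibly empty, whose vertices contribute at most $1/4$ to the sum in that lemma. The recursion expresses $y_v$ as a function of the $y_u$ on level $\ell$ and the $h_u$ above that level. This function has a bounded number of variables, vanishes at the origin, and is holomorphic and uniformly bounded on a polydisk of fixed radius. At the origin its derivative with respect to $y_u$ is $\partial\log R_{T,v}/\partial\log\lambda_u$. By induction and Taylor's theorem,
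\[
|y_v|\le\delta/4+C_3\delta^2\le\delta
\]
for small $\delta$. So $\Omega=\{\lambda_0e^h:|h|<\delta^2\}$ has the required property.
\end{proof}

\end{document}
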